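# Testing decision trees at constant distance

Claude

*Autonomous unpublished manuscript*

**Abstract.** Size-$s$ decision trees can be tested under the uniform distribution with $\tilde O(s)$ queries, while the best known lower bound at constant distance is $\tilde\Omega(\log s)$. Blanc, Lange and Tan asked for this exponential gap to be closed. They also gave a polylogarithmic-query tester that need only reject functions far from trees of size $s^{O(\log^2 s)}$, and asked how far this size can be reduced.

We show that, at an absolute constant distance, every adaptive two-sided tester needs $s^{\Omega(1/\log\log s)}$ queries. We also show that, for every constant $C$, distinguishing size-$s$ trees from functions $0.49$-far from size-$s^C$ trees needs $2^{(\log s)^{\Omega(1)}}$ queries. Thus polylogarithmic-query testing is impossible, even with any polynomial slack in the size. The proofs resemble the two-layer idea from relative-error monotonicity testing, with Hamming weight corresponding to decision tree depth.

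## 1 Introduction

Deciding from a few queries whether a Boolean function has a small decision tree is a basic problem in property testing [DLM+07, CGM11, BBM12, Bsh20, BLT22]. An *$\varepsilon$-tester for size $s$ versus size $S$* has black-box access to $f:\{0,1\}^n\to\{0,1\}$. With probability at least $2/3$, it must

- accept if $f$ is computed by a tree with at most $s$ leaves, and
- reject if every tree with at most $S$ leaves errs on more than an $\varepsilon$-fraction of inputs.

Standard testing is the case $S=s$. Throughout, $\varepsilon$ is a constant, and testers may be adaptive and make two-sided error.

**Motivation.** The best standard testers make $\tilde O(s)$ queries [CGM11, Bsh20]. They implicitly learn the whole tree, and the known $\tilde\Omega(\log s)$ lower bounds leave open whether exponentially fewer queries suffice.

Blanc, Lange and Tan [BLT22] showed that $\mathrm{poly}(\log s)\cdot\log n$ queries do suffice when $S=s^{O(\log^2s)}$. Their open problems include closing the exponential gap for $S=s$, and bringing their quasipolynomial $S$ down towards $s$. This paper shows that polylogarithmic query complexity is unattainable both for $S=s$ and for every $S=\mathrm{poly}(s)$.

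### 1.1 Our results

Both theorems hold for all sufficiently large $s$ and all $n\ge n_0(s)$, where $n_0(s)=\mathrm{poly}(s)$.

**Theorem 1 (Standard testing).** *Every $(1/500)$-tester for size-$s$ decision trees makes $s^{\Omega(1/\log\log s)}$ queries. Every $(1/500)$-tester for depth-$D$ decision trees makes $2^{\Omega(D/\log D)}$ queries.*

**Theorem 2 (Testing with slack).** *There are constants $c,\gamma>0$ such that, for every integer $1\le r\le\frac{\gamma\log\log s}{2\log\log\log s}$, every $0.49$-tester for size $s$ versus size $s^{(1+c)^r}$ makes at least $2^{(\log s)^{\gamma/r}}$ queries.*

Constant $r$ covers every polynomial slack. For the largest allowed $r$, the bound is still at least $2^{(\log\log s)^2}$. This gives:

**Corollary 3.** *A $0.49$-tester for size $s$ versus size $S$ that makes $\mathrm{poly}(\log s,\log n)$ queries must have*
$$S\ge s^{(\log s)^{\Omega(1/\log\log\log s)}}.$$

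The same bounds apply to the reconstruction algorithms of [BLT22]. These give query access to a size-$S$ tree that is close to $f$ whenever $f$ has size $s$, so comparing the tree with $f$ at $O(1)$ random points gives a tester.

The bounds also hold in the relative-error model of [CDH+25]. All our functions are balanced, so a random satisfying assignment can be found with two queries in expectation.

These results settle whether polylogarithmically many queries suffice. They do not determine the query complexity, since Theorem 1 is a factor of $\log\log s$ in the exponent short of a polynomial bound.

### 1.2 Technical overview

**Two layers.** Chen, De, Huang, Li, Nadimpalli, Servedio and Yang [CDH+25] observed that monotonicity lower bounds are held back by the $\sqrt n$ spread of the Hamming weight. They confine the nontrivial part of a function to two adjacent layers that carry a constant share of the relevant mass. This lets them use multiplexers with terms of linear size.

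Decision trees present a similar obstacle. If many gadgets are combined, the depth of a random input typically has a large spread. An approximating tree can then prune its deepest leaves and save far more than a constant factor in size, which pays for a few wasted queries everywhere else.

We remove the spread. Suppose that $s=2^D$. In the proof of Theorem 1, every leaf on which a tree is accurate has depth at least $D$, and depth $D+1$ always suffices. A good size-$s$ approximator must therefore put nearly all inputs on layer $D$, so a single wasted query matters. This lets us enforce a condition on $\Theta(D)$ of the tree's choices at once. We share this design principle with [CDH+25], but use none of its lemmas.

**Trees as provers.** To each bounded-degree graph we attach quadratic polynomials. Determining their values requires reading every variable, except one variable for each vertex of an independent set. This is true at every input, which is what removes the spread.

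A multiplexer uses some of these values as the address of fresh random bits. To find those bits, a tree must first give up one endpoint of each of certain edges. It therefore acts as a prover who commits to a message before seeing a challenge. The remaining edges are arranged so that the tree can stay on layer $D$ exactly when its messages pass a linear check.

**Hiding the answer.** The checks come from $k$ levels of secret sharing. If the secret is $0$, a prover can always pass. If it is $1$, every prover fails with constant probability. Fewer than $2^k$ queries reveal nothing about the secret. Each level costs depth $O(\log k)$, which gives Theorem 1.

For Theorem 2, a more robust game and a PCP of proximity separate the two layers by a constant factor. Composing the function with itself raises this factor to a power.

### 1.3 Related work

Diakonikolas et al. [DLM+07] gave the first $\mathrm{poly}(s)$-query tester, and the roughly logarithmic lower bounds are from [DLM+07, BBM12]. For one-sided testers, [BBM12] prove an $\Omega(s)$ bound. Bshouty [Bsh20] calls his tester almost optimal by appeal to Sağlam's $\Omega(k\log k)$ bound for $k$-variable parities [Sağ18]. Such a parity needs $2^k$ leaves, so in our setting these instances give at most $\log s\log\log s$. Another tester with quasipolynomial slack appears in [BH21].

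Koch, Strassle and Tan [KST23, KST24] reduce vertex cover to decision tree learning, and Loff and Milovanov [LM25] encode games in decision tree depth. Those results concern computational hardness, whereas ours count queries and are unconditional.

Several of our ingredients have earlier sources:

- The games combine secret sharing [Sha79] with the soundness argument for sum-check [LFKN92], in the spirit of [AW09, RVW13].
- Recommitting to the whole history in each round comes from [CFLS97].
- Multiplexers in testing lower bounds appear in [CWX17].
- For a single edge, our polynomial is Ambainis's four-bit function [Amb06], up to renaming and negation.
- Lemma 14 uses the expander replacement of [PY91].
- Lemma 16 is a standard simulation argument; compare [AGJ+17].

### 1.4 Future work

- **Polynomial bounds:** Is the query complexity at constant distance $s^{\Omega(1)}$ or $s^{o(1)}$?
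- **Slack:** Can the $\log\log\log s$ in Corollary 3 be removed?

## 2 Preliminaries

Logarithms are base two, and bits are elements of $\mathbb F_2$. Dummy variables do not change the distance to trees of a given size or depth, so it suffices to prove each bound for one value of $n$.

We assume that a tree never queries a variable twice on a path. During a run, the answers so far define the *current subcube*. A uniform input, conditioned on these answers, is uniform on that subcube. We identify leaves with subcubes. The number of leaves of $T$ is
$$|T|=\mathbf E_x\big[2^{\mathrm{depth}_T(x)}\big].\tag{1}$$

A function $f$ is *$(D,\delta)$-hard* if $|\mathbf E_x(-1)^{f(x)+T(x)}|\le\delta$ for every tree $T$ of depth at most $D$.

The first fact below is the minimum distance of the Reed–Muller code. The second is needed only in Section 6.

**Fact 4.** *A polynomial of degree at most two over $\mathbb F_2$ that is nonconstant on a subcube takes each value on at least a quarter of it.*

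**Fact 5.** *There are constants $\rho>0$ and $\Delta_0$ such that the following hold.*

1. *(PCPs of proximity [BGH+06, DR06, Din07].) For every satisfiable circuit $\Psi$ on variables $Y$, there is a 3-CNF on variables $Y\cup Z$ with $\mathrm{poly}(|\Psi|)$ clauses and two properties. Every satisfying assignment of $\Psi$ extends to one of the 3-CNF. An assignment whose $Y$-part has relative distance $\delta$ from $\Psi^{-1}(1)$ violates at least a $\rho\delta$-fraction of the clauses.*
2. *(Expanders; see [HLW06].) For every $m$, there is an $m$-vertex graph of maximum degree at most $\Delta_0$ in which every set $U$ of at most $m/2$ vertices has at least $\rho|U|$ neighbors outside $U$.*
3. *(Gilbert–Varshamov.) For every $m$, there is a binary linear code of dimension $m$, length $O(m)$ and relative distance at least $1/4$.*

## 3 Some general results on sharing schemes

**Definition 6.** A *$k$-level sharing scheme* builds a list of bits, called *entries*, in $R$ rounds. Each entry has a predetermined level in $\{0,\dots,k\}$. The list starts with a secret $b$ of level $k$.

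Round $t$ takes a *mask* $a_t\in\mathbb F_2^{h_t}$ and a *challenge* $\alpha_t\in\{0,1\}^{m_t}$, and appends $h_t$ entries. The $i$-th of these is $a_{t,i}$ plus a linear combination of entries from before round $t$ whose level is exactly one higher than its own. The coefficients are determined by $\alpha_t$.

We write $\mathrm{out}(b,a,\alpha)$ for the final vector of level-$0$ entries. For fixed $\alpha$, it is linear in $(b,a)$.

A *strategy* $A$ assigns a round-$t$ mask to every challenge prefix $\alpha_{<t}$. Let $A[\alpha]$ be its sequence of masks along $\alpha$. A secret and a strategy define the *table*
$$\omega(\alpha)=\mathrm{out}(b,A[\alpha],\alpha).$$
Let $\mathcal E_{\rm yes}$ and $\mathcal E_{\rm no}$ be the distributions of $\omega$ for uniformly random $A$, with $b=0$ and $b=1$ respectively.

**Lemma 7.** *An adaptive algorithm that looks up fewer than $2^k$ values $\omega(\alpha)$ has the same output distribution under $\mathcal E_{\rm yes}$ and $\mathcal E_{\rm no}$.*

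*Proof.* The probability of a transcript depends only on the marginal of $\omega$ on the positions it contains. So fix a set $Q$ of fewer than $2^k$ challenge sequences. It suffices to find a strategy $B$ with $\mathrm{out}(1,B[\alpha],\alpha)=0$ for all $\alpha\in Q$. The bijection $A\mapsto A+B$ then matches the two marginals on $Q$.

Let $\nu(\pi)$ count the sequences in $Q$ that extend a prefix $\pi$. We define $B$ on longer and longer prefixes, maintaining this invariant: *if the list at $\pi$ has a nonzero entry of level $j$, then $\nu(\pi)<2^j$.* It holds at the empty prefix.

At $\pi$, let $\alpha^*$ be a next challenge that maximizes $\nu(\pi\alpha^*)$. Choose the mask so that all new entries vanish under $\alpha^*$. The invariant then holds at $\pi\alpha^*$.

Any other challenge $\alpha'$ has $\nu(\pi\alpha')\le\nu(\pi)/2$. Under $\alpha'$, a new entry of level $j$ is a difference of two combinations of old entries of level $j+1$. If it is nonzero, then $\nu(\pi)<2^{j+1}$, so $\nu(\pi\alpha')<2^j$. The invariant is preserved.

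Each $\alpha\in Q$ has $\nu(\alpha)=1$, so its level-$0$ entries vanish. ∎

Say that a mask sequence $a$ is *accepted at $\alpha$* if $\mathrm{out}(0,a,\alpha)=\omega(\alpha)$. If $b=0$, then $A[\alpha]$ is always accepted.

If $b=1$, define the *discrepancy list* of $(a,\alpha)$ to be the list built from secret $1$, masks $a+A[\alpha]$ and challenges $\alpha$. By linearity, $a$ is accepted exactly when all level-$0$ entries of this list vanish.

We use two schemes. In each, we call certain rounds *lucky*. For fixed $A$, whether round $t$ is lucky depends only on $(a_{\le t},\alpha_{\le t})$. The probabilities below are over uniform $\alpha_t$, with $a_{\le t}$ and $\alpha_{<t}$ fixed arbitrarily.

**The sequential scheme.** Let $R=k$ and $\beta=\lceil\log 4k\rceil$, and identify $\mathbb F_2^\beta$ with $\mathbb F_{2^\beta}$. All challenges have $\beta$ bits. Put $\sigma_0=b$. Round $t$ appends the bits of $\sigma_t$ at level $k-t$, where
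$$\sigma_t=a_t+\alpha_t\sigma_{t-1}\in\mathbb F_{2^\beta}\quad(t<k),\qquad \sigma_k=a_k+\langle\alpha_k,\sigma_{k-1}\rangle\in\mathbb F_2.$$
Round $t$ is lucky if $\sigma_{t-1}\ne0$ and $\sigma_t=0$ in the discrepancy list. Since $\sigma_t$ is uniform whenever $\sigma_{t-1}\neq0$, we have:

> **(S)** Round $t<k$ is lucky with probability at most $1/(4k)$, and round $k$ with probability at most $1/2$. An accepted sequence has a lucky round.

**The parallel scheme.** Let $R=12k$. Every round appends one entry of each level $0,\dots,k-1$, and the challenge lists all the coefficients. Thus $\sum_t m_t=O(k^3)$.

The *height* of the discrepancy list is the least level of a nonzero entry. It starts at $k$ and never increases. A round is lucky if the height is positive and the round leaves it unchanged. At height $j>0$, the new entry of level $j-1$ is uniform. Hence:

> **(P)** Each round is lucky with probability at most $1/2$. In an accepted sequence, fewer than $k$ rounds are not lucky.

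## 4 A class of functions for lower bounds

### 4.1 The polynomials of a graph

Let $G$ be a simple graph of maximum degree at most a constant $\Delta$. At each vertex, assign the incident edges to distinct *ports* in $[\Delta]$. Give each vertex $u$ its own variables $x_{u,\theta}$, one for each $\theta\in\mathbb F_2^\Delta$, and put
$$\kappa_u=\sum_\theta x_{u,\theta},\qquad\lambda_{u,i}=\sum_\theta\theta_i\,x_{u,\theta}.$$
An edge joining port $i$ of $u$ to port $j$ of $v$ has the polynomial
$$\kappa_u\kappa_v+\lambda_{u,i}+\lambda_{v,j}.$$
An unused port $i$ of $u$ has the polynomial $\lambda_{u,i}$.

In a subcube $C$, a vertex is *open* if one of its variables is free, and *closed* otherwise.

**Lemma 8.** *The following hold on every subcube $C$.*

1. *If both ends of an edge are open, its polynomial is nonconstant.*
2. *Suppose port $i$ of $u$ is unused or leads to a closed vertex $v$. Put $\zeta_i=0$ or $\zeta_i=\kappa_v$ respectively. Then the polynomial at this port is a constant plus $\sum_{\theta:\theta_i\ne\zeta_i}x_{u,\theta}$.*
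3. *If $u$ is open and all its $\Delta$ polynomials are constant, then its neighbors are closed and it has exactly one free variable.*

*Proof.* For (1), the product of a free variable from each end has coefficient $1$. For (2), the coefficient of $x_{u,\theta}$ is $\zeta_i+\theta_i$. For (3), the neighbors are closed by (1), and then by (2) only $x_{u,\zeta}$ can be free. ∎

### 4.2 The multiplexer

**Definition 9.** A *check system* for a sharing scheme consists of encodings $E_t(a_{\le t})\in\{0,1\}^{L_t}$ and graphs $G_{\alpha,w}$. There is one graph for each challenge sequence $\alpha$ and each possible output $w$. The graphs share a set of $N$ vertices, have maximum degree at most $\Delta$, and satisfy:

1. The vertices include *literals* $(t,i,z)$ for $t\in[R]$, $i\in[L_t]$ and $z\in\{0,1\}$. Each *pair* $(t,i,0),(t,i,1)$ is an edge that uses port $1$ at both ends.
2. Each graph has a partition of its vertices into $\mu$ cliques, which include the pairs.
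3. If $\mathrm{out}(0,a,\alpha)=w$, then $G_{\alpha,w}$ has an independent set of size $\mu$ containing all the *literals of $a$*, namely the vertices $(t,i,E_t(a_{\le t})_i)$.

Given a check system and a table $\omega$, we define $f_\omega$ through a rooted tree called the *multiplexer*. Each node owns a private set of variables. An internal node has a list of polynomials, and one child for each bit string of the same length as the list. An input moves to the child named by the values of the polynomials.

Every path consists of a commit node followed by a coin node for each $t=1,\dots,R$, then a check node, and then a terminal.

- A **commit node** of round $t$ owns variables for the $2L_t$ literals of that round. Its polynomials are those of the $L_t$ pair edges.
- A **coin node** of round $t$ owns $m_t$ variables, which are also its polynomials. Their values form $\alpha_t$.
- A **check node** reached with challenges $\alpha$ owns variables for the non-literal vertices. Its polynomials are the remaining polynomials of $G_{\alpha,\omega(\alpha)}$, using the literal variables of its ancestors. We pad this list with zeros to length $\Delta N$.
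- A **terminal** $\ell$ owns $p_\ell\ge1$ variables. On inputs that reach $\ell$, the value of $f_\omega$ is their parity.

The set of variables does not depend on $\omega$. Let $\ell(x)$ be the terminal that $x$ reaches, and put
$$d_0=2^\Delta N-\mu+\sum_tm_t,\qquad d(x)=d_0+p_{\ell(x)}.$$
The nodes on the path of $x$ own exactly $d(x)+\mu\le2d(x)$ variables. The value $f_\omega(x)$ can be computed by reading these variables and making one lookup in $\omega$. The terminal parities make $f_\omega$ balanced.

Reaching a node is a conjunction of equations of degree at most two. So Fact 4 gives, for every node $v$ and subcube $C$,
$$\Pr_{x\in C}[x\text{ reaches }v]\ \text{ is either $1$ or at most }3/4.\tag{2}$$

**Lemma 10.** *If $\omega$ has secret $0$, then $f_\omega$ has a decision tree that makes exactly $d(x)$ queries on every input $x$.*

*Proof.* The tree follows the multiplexer and plays the masks $a=A[\alpha]$. At the commit node of round $t$ it knows $\alpha_{<t}$, and hence $a_{\le t}$.

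In each pair, it reads all variables of the literal that is not a literal of $a$. It then reads the variables of the other literal that have $\theta_1\ne\zeta_1$. By Lemma 8(2), this determines the pair's polynomial. At coin nodes it reads everything.

At the check node $a$ is accepted, so Definition 9(3) supplies an independent set $I$ of size $\mu$. The tree reads all remaining variables of vertices outside $I$. This defines the whole vector $\zeta$ for each $u\in I$. The tree then reads the remaining variables of $u$ except $x_{u,\zeta}$, which was not read earlier. By Lemma 8(2), all polynomials are now determined.

Finally it reads the terminal's variables. It has read every variable on the path except $\mu$ of them, and no others. ∎

**Lemma 11.** *Let $\omega$ be any table. Suppose all points $x$ of a subcube $C$ reach the same terminal, and that terminal's variables are fixed in $C$. Then $C$ has codimension at least $d(x)$. If equality holds, then $C$ fixes no variable off the path, and the open vertices on the path form an independent set of size $\mu$.*

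*Proof.* All polynomials on the path are constant, so the coin variables are fixed. By Lemma 8(3), the free variables on the path belong to distinct vertices, and these vertices form an independent set. There are at most $\mu$ of them, by Definition 9(2). ∎

### 4.3 Extracting a prover from a decision tree

Fix a table with secret $1$, its strategy $A$, and a decision tree $T$. For a node $v$, let $X_v$ be the set of variables owned by $v$ and its descendants.

For an input $x$, let $v_t$ be the round-$t$ coin node on its path. Let $C_t$ be the current subcube just before $T$ first queries a variable in $X_{v_t}$, or the final leaf if it never does.

Define the *snapshot* $W_t\in\{0,1\}^{L_t}$ by setting $W_{t,i}=1$ exactly when the literal $(t,i,0)$ on the path is closed in $C_t$. Lemma 8(1) gives:

> **(W)** If the polynomial of pair $(t,i)$ is constant on $C_t$ and the literal $(t,i,z)$ is open in $C_t$, then $W_{t,i}=z$.

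Fix any rule that computes a sequence $\hat a^{(t)}$ of $t$ masks from $W_1,\dots,W_t$. Let $\mathcal L_t$ be the event that round $t$ is lucky for $(\hat a^{(t)},\alpha_{\le t})$.

**Lemma 12.** *For uniform $x$, the probability bounds in (S) and (P) hold for $\mathcal L_t$, even conditioned on the outcomes of $\mathcal L_1,\dots,\mathcal L_{t-1}$.*

*Proof.* Fix a round-$t$ coin node $v$ and the values of all variables outside $X_v$. These determine whether $v_t=v$. If so, they also determine $\alpha_{<t}$.

They determine $C_1,\dots,C_t$ as well, because $X_v\subseteq X_{v_j}$ for $j\le t$. Hence they determine $\hat a^{(t)}$ and the earlier events. The challenge $\alpha_t$ consists of variables in $X_v$, so it is still uniform. ∎

## 5 A lower bound for standard testing

### 5.1 Distributions $\mathcal D_{\rm yes}$ and $\mathcal D_{\rm no}$

Use the sequential scheme with $E_t(a_{\le t})=a_t$. Number the mask bits $a^1,\dots,a^h$, where $h=(k-1)\beta+1$. The condition $\mathrm{out}(0,a,\alpha)=w$ is a single equation $\sum_ig_ia^i=w$ over $\mathbb F_2$.

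The graph $G_{\alpha,w}$ tracks the partial sums of this equation. Besides the pairs, it has for each $i\in[h]$ a clique of vertices $[i,\tau,\tau']$ with $\tau,\tau'\in\mathbb F_2$. We require $\tau=0$ when $i=1$, and $\tau'=w$ when $i=h$. The last two vertices are named by $\tau$ alone, so the vertex set does not depend on $w$. Join $[i,\tau,\tau']$ to

- each vertex $[i+1,\upsilon,\upsilon']$ with $\upsilon\ne\tau'$, and
- the literal "$a^i=z$" whenever $\tau+\tau'\ne g_iz$.

The maximum degree is at most $9$, and $\mu=2h$. An independent set of size $\mu$ chooses a value for every bit, together with consistent partial sums that end in $w$. So one exists containing the literals of $a$ if and only if $a$ satisfies the equation. This is a check system with $d_0=O(k\log k)$.

Given $s$, put $D=\lfloor\log s\rfloor$. Take the largest $k$ with $d_0\le D/3$, so that $k=\Theta(D/\log D)$. Fix a set $P$ of $\lfloor2^\beta(s/2^D-1)\rfloor$ first challenges. Set $p_\ell=D-d_0+1$ if the path to $\ell$ has $\alpha_1\in P$, and $p_\ell=D-d_0$ otherwise. Then $d(x)\in\{D,D+1\}$, and
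$$s-2^{D-\beta}\le\mathbf E\big[2^{d(x)}\big]\le s.\tag{3}$$
The number of variables is $2^{O(D)}=\mathrm{poly}(s)$.

Let $\mathcal D_{\rm yes}$ and $\mathcal D_{\rm no}$ be the distributions of $f_\omega$ for $\omega\sim\mathcal E_{\rm yes}$ and $\omega\sim\mathcal E_{\rm no}$. By Lemma 10, (1) and (3), every function in the support of $\mathcal D_{\rm yes}$ has a tree of size at most $s$.

**Lemma 13.** *For every $f$ in the support of $\mathcal D_{\rm no}$, every tree of size at most $s$ errs on more than a $1/500$-fraction of inputs.*

*Proof of Theorem 1, assuming Lemma 13.* A query to $f_\omega$ costs one lookup in $\omega$. By Lemma 7, a tester therefore needs at least $2^k=s^{\Omega(1/\log\log s)}$ queries.

For depth, take $s=2^D$. Then $P$ is empty and the yes-functions have depth $D$. Every depth-$D$ tree has size at most $s$, so the same argument applies. ∎

### 5.2 Proof of Lemma 13

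Let $T$ have size at most $s$ and error $\varepsilon$. Call a leaf

- *deep* if its depth exceeds $d(x)$ for every $x$ in it;
- *tight* if it satisfies the hypothesis of Lemma 11 and equality holds there;
- *bad* otherwise.

**Step 1: bad leaves are rare.** A bad leaf $C$ has depth at most $D+1<2(D-d_0)$. It therefore fixes all the variables of at most one terminal.

If every point of $C$ reached such a terminal, Lemma 11 would make $C$ tight or deep. So by (2), at least a quarter of $C$ reaches terminals that have a free variable. On that part $f$ is balanced. Hence $T$ errs on at least $1/8$ of $C$, and $\Pr[\text{bad}]\le8\varepsilon$.

**Step 2: nearly all inputs reach tight leaves.** By (1),
$$s\ge\mathbf E\big[2^{d(x)}(1-\mathbf 1_{\rm bad}+\mathbf 1_{\rm deep})\big]\ge\mathbf E\big[2^{d(x)}\big]-2^{D+1}\Pr[\text{bad}]+2^D\Pr[\text{deep}].$$
With (3), this gives $\Pr[\text{deep}]\le2\Pr[\text{bad}]+2^{-\beta}$. Therefore
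$$\eta:=\Pr[\text{not tight}]\le24\varepsilon+2^{-\beta}.$$

**Step 3: the tree rarely looks ahead.** Call a query *premature* if some point of the current subcube does not reach the node that owns the queried variable.

Condition on the run up to the first premature query. By (2), the owner is off the path of $x$ with probability at least $1/4$. In that case the final leaf is not tight, by Lemma 11. So a premature query occurs with probability at most $4\eta$.

**Step 4: the remaining runs are lucky.** Suppose that a run has no premature query and ends in a tight leaf. Its open vertices form an independent set of size $\mu$, so they include the literals of an accepted sequence $a$.

These literals are open in every $C_t$. The tree reads the terminal's variables, so it does query a variable in $X_{v_t}$. The first such query is not premature, so the round-$t$ pair polynomials are constant on $C_t$. By (W), $W_t=a_t$ for every $t$.

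Take $\hat a^{(t)}=(W_1,\dots,W_t)$. By (S), some $\mathcal L_t$ occurs on this run. By Lemma 12, the probability that some $\mathcal L_t$ occurs is at most $3/4$. Hence
$$1\le\eta+4\eta+3/4.$$
So $\eta\ge1/20$, and $\varepsilon\ge1/480-o(1)>1/500$. ∎

## 6 A lower bound for testing with slack

### 6.1 A robust check system

Use the parallel scheme, which has $kR$ mask bits. Let $\mathrm{Enc}$ be a code of dimension $kR$ from Fact 5(3), and pad shorter messages with zeros. For each $\alpha$ and $w$, consider the strings
$$\big(\mathrm{Enc}(a_{\le1}),\dots,\mathrm{Enc}(a_{\le R})\big)\quad\text{with}\quad\mathrm{out}(0,a,\alpha)=w.$$
They form an affine space. It is nonempty, because every level-$0$ entry has its own mask bit. A circuit $\Psi_{\alpha,w}$ of size $\mathrm{poly}(k)$, on a variable set $Y$, recognizes this space.

Let $M_0=\mathrm{poly}(k)$ bound the number of clauses that Fact 5(1) produces for these circuits. Let $M\ge\max(M_0,k^4)$ be any multiple of $|Y|$. Define $E_t(a_{\le t})$ by repeating each bit of $\mathrm{Enc}(a_{\le t})$ exactly $M/|Y|$ times. These encodings have length $L=M/R$ and relative distance at least $1/4$.

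**Lemma 14.** *These encodings have a check system with $N=11M$, $\mu=5M$ and $\Delta=O(1)$ that satisfies the following, for an absolute constant $K\ge1$. If $I$ is independent in $G_{\alpha,w}$ and $|I|\ge\mu-e$, then there is an $a$ with $\mathrm{out}(0,a,\alpha)=w$ such that $I$ contains all but at most $Ke$ literals of $a$.*

*Proof.* Take the 3-CNF for $\Psi_{\alpha,w}$, with exactly three variable occurrences per clause and repetitions allowed. Repeat its clauses cyclically until there are $M$ of them. This loses at most a factor of two in $\rho$.

A *pair for a variable* is an edge whose ends stand for the variable's two values. The $M$ literal pairs serve as pairs for the variables in $Y$, with $M/|Y|$ for each. Complete the graph as follows.

- Add a new pair for each of the $3M$ occurrences.
- Add a triangle for each clause, with one corner per occurrence. Join each corner to the end of its occurrence's pair that makes the occurrence false.
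- For each variable, place an expander from Fact 5(2) on the set of all its pairs. For adjacent pairs, join the $0$-end of each to the $1$-end of the other.

The pairs and triangles are the $5M$ cliques. A satisfying assignment gives an independent set that meets all of them, so this is a check system.

Now let $I$ miss at most $e$ cliques. Give each variable the majority value among those of its pairs that $I$ meets, breaking ties arbitrarily. Call a pair *faulty* if $I$ does not contain its end for that value.

The pairs in which $I$ takes the minority value make up at most half of their expander. Their outside neighbors are all missed by $I$. So there are at most $e+e/\rho$ faulty pairs in total.

For every violated clause, either its triangle is missed or the pair of its chosen corner is faulty. Hence $O(e)$ clauses are violated. By Fact 5(1), the assignment to $Y$ has relative distance $O(e/M)$ from the encoding of some $a$ with $\mathrm{out}(0,a,\alpha)=w$.

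A literal of $a$ that is missing from $I$ lies in a faulty pair, or belongs to a variable on which these two strings differ. There are $O(e)$ literals of each kind. ∎

Define $f_\omega$ from this check system with $p_\ell=1$ for every terminal. Then $d(x)$ is the constant
$$d=(11\cdot2^\Delta-5)M+O(k^3).$$
Put $\xi=1/(50K)$. Theorem 2 follows from the next two lemmas.

**Lemma 15.** *If $\omega$ has secret $1$, then $f_\omega$ is $(d+\xi M,\ d\cdot2^{-\Omega(k)})$-hard.*

Write $F\circ g$ for the function obtained by replacing each variable of $F$ with a copy of $g$ on its own block of variables.

**Lemma 16.** *Let $D_1,D_2$ be positive integers. If $F$ is $(D_1,\delta_1)$-hard, and $g$ is balanced and $(D_2,\delta_2)$-hard, then $F\circ g$ is $(D_1D_2,\ \delta_1+D_1D_2\delta_2)$-hard.*

### 6.2 Proof of Theorem 2

Put $D=\lfloor(\log s)^{1/r}\rfloor$ and $k=\lfloor D^{2\gamma}\rfloor$. Here $\gamma$ is a constant small enough that $M_0$, $|Y|$ and $k^4$ are all $o(D)$. Write $H=(\log s)^{\gamma/r}$. The bound on $r$ gives
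$$H\ge(\log\log s)^2,\qquad k=(1-o(1))H^2,\qquad(2D)^r\le\log^2s.$$

Take $M$ to be the largest multiple of $|Y|$ for which $d\le D$. Then $d=(1-o(1))D$ and $M=\Theta(D)$. So, for a small absolute constant $c>0$, the integer $D'=\lceil(1+3c)D\rceil$ satisfies $D'\le d+\xi M\le2D$.

Let $F_\omega$ be the $r$-fold composition of $f_\omega$ with itself. It has $2^{O(rD)}=\mathrm{poly}(s)$ variables, since $rD\le D^r\le\log s$.

**Yes case.** If $\omega$ has secret $0$, then Lemma 10 gives $F_\omega$ a tree of depth at most $D^r\le\log s$. This tree has size at most $s$.

**No case.** If $\omega$ has secret $1$, then Lemmas 15 and 16 show that $F_\omega$ is $(D'^{\,r},\delta)$-hard, where
$$\delta\le r(2D)^r\cdot D\,2^{-\Omega(k)}=o(1).$$
For large $s$ we have $D'^{\,r}\ge(1+2c)^r\log s$. Truncating a tree of size $s^{(1+c)^r}$ at depth $D'^{\,r}$ therefore changes it on a fraction of inputs at most
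$$s^{(1+c)^r-(1+2c)^r}\le s^{-c}.$$
So every tree of that size has error at least $1/2-o(1)$.

**Queries.** Evaluating $f_\omega$ takes one lookup in $\omega$ and at most $2D$ input bits. Evaluating $F_\omega$ recursively thus takes at most $(2D)^r\le\log^2s$ lookups. By Lemma 7, a tester needs at least $2^k/\log^2s\ge2^H$ queries. ∎

### 6.3 Proofs of Lemmas 15 and 16

*Proof of Lemma 15.* Let $T$ have depth at most $d+\xi M\le2d$. Let $\mathsf{Hit}$ be the event that $T$ queries the variable of the terminal $\ell(x)$. Outside $\mathsf{Hit}$, flipping that variable preserves both the run and the path, and flips $f_\omega$. So it suffices to bound $\Pr[\mathsf{Hit}]$.

**Step 1: the tree rarely jumps ahead.** Call a node *remote* for a subcube if at least $k$ polynomials of its proper ancestors are nonconstant there. Each polynomial on a path shares variables with fewer than $2\Delta$ others. So at least $k/(2\Delta)$ of the nonconstant ones have disjoint sets of variables. By Fact 4, a uniform point of the subcube reaches a given remote node with probability at most $(3/4)^{k/(2\Delta)}$.

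Let $\mathsf{Jump}$ be the event that $T$ at some time queries a variable in $X_v$, where $v$ is on the path of $x$ and is remote for the current subcube.

For a given query, consider the first remote node on the way from the root to the owner of the queried variable. This node is determined by the run so far, and $x$ must reach it for the query to cause $\mathsf{Jump}$. Hence
$$\Pr[\mathsf{Jump}]\le2d\,(3/4)^{k/(2\Delta)}.$$

**Step 2: a hit yields an accepted sequence.** Suppose that $\mathsf{Hit}$ occurs and $\mathsf{Jump}$ does not. Let $C$ be the current subcube just before the terminal's variable is queried. Fewer than $k$ polynomials on the path are nonconstant on $C$. At least $\mu-\xi M$ of the $d+\mu$ path variables are free in $C$.

Discard the terminal's variable, the free coin variables, and all variables of vertices involved in nonconstant polynomials. This removes $O(k)$ variables. By Lemma 8(3), the remaining free variables lie in distinct vertices that form an independent set $I$, with
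$$|I|\ge\mu-\xi M-O(k).$$
By Lemma 14, $I$ contains all but $M/50+O(k)\le RL/40$ literals of some accepted sequence $a$.

**Step 3: most snapshots decode to this sequence.** Call a round *faithful* if $I$ misses at most $L/10$ of the literals of $a$ from that round. At least $3R/4$ rounds are faithful. Define $\hat a^{(t)}$ to be the sequence whose encoding under $E_t$ is nearest to $W_t$, with ties broken in a fixed way.

Since $C\subseteq C_t$, the vertices of $I$ are open in $C_t$. Since $\mathsf{Jump}$ does not occur, fewer than $k$ of the round-$t$ pair polynomials are nonconstant on $C_t$. In a faithful round, (W) therefore shows that $W_t$ differs from $E_t(a_{\le t})$ in at most $L/10+k<L/8$ positions. By the distance of the code, $\hat a^{(t)}=a_{\le t}$.

**Step 4: too many rounds are lucky.** By (P), fewer than $k$ rounds are not lucky for $a$. So more than $3R/4-k=2R/3$ of the events $\mathcal L_t$ occur. By Lemma 12 and the Azuma–Hoeffding inequality, this has probability at most $e^{-R/18}$.

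Thus $\Pr[\mathsf{Hit}]\le\Pr[\mathsf{Jump}]+e^{-R/18}\le d\cdot2^{-\Omega(k)}$. ∎

*Proof of Lemma 16.* Consider any tree of depth at most $D_2$ on one block, and any $z\in\{0,1\}$. Since $g$ is balanced, the tree's leaf distributions under a uniform input and under a uniform element of $g^{-1}(z)$ have total variation distance
$$\tfrac12\sum_C\Pr[C]\,\big|\mathbf E[(-1)^g\mid C]\big|\le\delta_2/2.\tag{4}$$

Let $T$ have depth at most $D_1D_2$. Generate its input by drawing a uniform string $y$ and then drawing block $i$ uniformly from $g^{-1}(y_i)$. The input is uniform, and the correct output is $F(y)$.

Consider two ways of answering the queries to block $i$.

- The *true* way samples each answer conditioned on $g=y_i$ and on the earlier answers in that block.
- The *lazy* way answers the first $D_2$ queries with fair coins and then continues in the true way. If the conditioning event is empty, it answers $0$.

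In hybrid $j$, the first $j$ blocks that $T$ touches are lazy and the others are true. To compare hybrids $j-1$ and $j$, fix $y$ and the randomness used for every block other than the $j$-th one touched. The identity of that block is then fixed, and the first $D_2$ queries to it form a decision tree. Both hybrids continue by the same rule after these queries. By (4), the two hybrids are within total variation distance $\delta_2/2$.

At most $D_1D_2$ blocks are touched. So making all blocks lazy changes the correlation of $T$ with $F(y)$ by at most $D_1D_2\delta_2$.

The all-lazy process reads $y_i$ only if block $i$ receives more than $D_2$ queries. It is therefore a randomized decision tree of depth at most $D_1$ on $y$, and its correlation with $F$ is at most $\delta_1$ in absolute value. ∎
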